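\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{defn}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}

\newcommand{\pr}{\noindent{\bf Proof}. }
\newcommand{\res}{\noindent{\bf Remarks}. }
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{{\cal A}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cO}{{\cal O}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\bbE}{{\mathbb{E}}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{The quasiparticle weight of a mobile impurity in a Fermi sea}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
One impurity moves in an infinite ideal Fermi gas in two or three dimensions. At weak coupling we prove that there is a ground state with positive overlap with the undisturbed Fermi sea, so that recoil removes Anderson's orthogonality catastrophe. The allowed coupling does not depend on the mass of the impurity. The result covers finite range potentials, the Hubbard model with one reversed spin, and renormalized delta function potentials when the impurity hops on a lattice.
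\end{abstract}

\section{Introduction}

An impurity with kinetic energy $\ep(p)$ is immersed in an ideal gas of spinless fermions in $\bbR^d$, $d=2,3$. Formally the energy is
\begin{equation}
H=\ep(-i\nabla_y)+\sum_i\big(-\Delta_{x_i}+V(x_i-y)\big).
\end{equation}
The gas is infinitely extended, at positive density and zero temperature. The bare state consists of the filled Fermi sea and an impurity of momentum zero. Its squared overlap with the ground state is the \textit{quasiparticle weight} $Z$. The question is whether $Z>0$. If so, the impurity survives as a particle, the Fermi polaron, and $Z$ is the weight of the sharp line seen in experiments \cite{SWSZ09}.

If the impurity cannot move the answer is no. This is Anderson's orthogonality catastrophe \cite{And67}, established rigorously in \cite{KOS14}, \cite{GKM14}, \cite{GKMO16}. It has long been expected that recoil restores $Z>0$ for $d\geq2$ \cite{GNRC69}, \cite{RK95}, \cite{Ros99}, although it fails to do so for $d=1$ \cite{CZ93}.

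The mathematical work on mobile impurities concerns the construction of the Hamiltonian and bounds on its energy \cite{MS17}, \cite{GL18}, \cite{GL19}, \cite{MS19}, and the dynamics at high density \cite{JMPP17}. We know of no earlier proof that $Z>0$. One difficulty is that particle-hole pairs of arbitrarily small energy can absorb a finite momentum. Thus recoil does not raise the bottom of the spectrum, and the usual operator estimates diverge logarithmically, just as they do for a fixed impurity.

We prove that $Z>0$ at weak coupling, for every finite mass $M$, with a lower bound that is a small negative power of $M$ when $M$ is large. For $\ep(p)=p^2/M$ we allow any small bounded potential of finite range. For an impurity hopping on a lattice we also allow a delta function, and we treat the Hubbard model. The combination of $\ep(p)=p^2/M$ with an exact delta function is not covered.

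Our renormalization of the delta function follows the work of Dimock and Rajeev \cite{DR04} on bosons with point interactions, which builds on \cite{Raj99}. They factor the interaction through the space of an auxiliary particle, the \textit{angel}. On that space the problem reduces to an operator $\Phi$, which is a large renormalized term plus a bounded term. A similar operator appears on the world line of the impurity, and we borrow their terminology for it. The same splitting then holds uniformly in the cutoff, the path, and the length of the time interval. It turns the problem into a Gibbs measure on paths with a borderline interaction of order $|t-s|^{-2}$. The remaining step is to show that the paths still spread out under this measure, which makes the interaction summable.

Determinants on the time axis have been used for impurities since Nozi\`eres and De Dominicis \cite{ND69}. The criterion we use for a ground state is familiar from Nelson's model \cite{LMS02}. The spreading estimate rests on a variant of an inequality of Kesten \cite{Kes69}.

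\section{Fixed impurity}

\subsection{fermions}

Take the fermion mass to be $1/2$ and the Fermi momentum to be $1$. The one-particle energy, measured from the Fermi level, is $h=-\Delta-1$, with symbol $\om(k)=k^2-1$. Let $\cF$ be the antisymmetric Fock space over $L^2(\bbR^d)$, with vacuum $\Om$ and operators $b(k),b^*(k)$. The vector $\Om$ is the filled Fermi sea in infinite volume, and $b^*(k)$ creates a particle if $|k|>1$ and a hole if $|k|<1$. The energy and momentum of the gas are
\begin{equation}
H_0=\int|\om(k)|\,b^*(k)b(k)\,dk,\qquad P_0=\int \textrm{sgn}(\om(k))\,k\ b^*(k)b(k)\,dk .
\end{equation}
A physical fermion is annihilated by
\begin{equation}
a(f)=\int_{|k|>1}\overline{\hat f(k)}\,b(k)\,dk+\int_{|k|<1}\overline{\hat f(k)}\,b^*(k)\,dk .
\end{equation}
These operators obey the canonical anticommutation relations, and $\|a(f)\|=\|f\|$. With $f_x=f(\cdot-x)$ and $t\geq0$ we have
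\begin{equation}\label{move}
e^{-tH_0}a^*(f)=a^*(e^{-th}f)e^{-tH_0},\qquad e^{-ixP_0}a(f)e^{ixP_0}=a(f_x).
\end{equation}

\subsection{point interaction}

For $1\leq\La<\infty$ approximate the delta function by $\rho=\rho_\La$, where $\hat\rho(k)=(2\pi)^{-d/2}e^{-k^2/2\La^2}$. Fix $\al>0$ and define $g=g_\La$ by
\begin{equation}\label{g}
g^{-1}=\al+\int\frac{e^{-k^2/\La^2}}{k^2+1}\frac{dk}{(2\pi)^d}=\al+\int_0^\infty e^{-t}p_{t+\de}(0)\,dt .
\end{equation}
Here $\de=\La^{-2}$ and $p_t(x)=(4\pi t)^{-d/2}e^{-x^2/4t}$. An impurity fixed at the origin is described by
\begin{equation}
K_\La=H_0-g\,a^*(\rho)a(\rho).
\end{equation}
The corresponding one-particle operator is $h_\La=h-g\rho(\rho,\cdot)$. With $r_0=(1-\Delta)^{-1}$, the choice (\ref{g}) gives
\begin{equation}\label{krein}
(h_\La+2)^{-1}=r_0+\al^{-1}\,r_0\rho\,(r_0\rho,\cdot).
\end{equation}
Since $r_0\rho$ converges in $L^2$ as $\La\to\infty$, this tends to the resolvent of a point interaction \cite{AGHH88}. For $d=2$ the binding energy is $e^{-4\pi\al}$. For $d=3$ the scattering length is $(1-4\pi\al)^{-1}$. So large $\al$ means weak coupling.

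\begin{thm}\label{one} \
\begin{enumerate}
\item For each $t>0$, $e^{-tK_\La}$ converges in norm as $\La\to\infty$.
\item $K_\La$ converges in the norm resolvent sense to a self-adjoint operator $K_\infty$ which is bounded below.
\end{enumerate}
\end{thm}

\pr
\begin{enumerate}
\item We have $e^{-th_\La}=F((h_\La+2)^{-1})$ with $F\in C_0^\infty(\bbR)$ independent of $\La$. Fourier inversion and Duhamel's formula give $\|F(A)-F(A')\|_1\leq C_F\|A-A'\|_1$ for self-adjoint $A,A'$. By (\ref{krein}), the difference $e^{-th_\La}-e^{-th}$ is therefore trace class and converges in trace norm. Write it as $\sum_jf_j(f_j',\cdot)$ with $\sum_j\|f_j\|\|f_j'\|<\infty$. Then
\begin{equation}\label{wick}
e^{-tK_\La}=\sum_{n\geq0}\frac1{n!}\sum_{j_1,\dots,j_n}a^*(f_{j_1})\cdots a^*(f_{j_n})\,e^{-tH_0}\,a(f'_{j_n})\cdots a(f'_{j_1}).
\end{equation}
To see this, expand in the Dyson series and use (\ref{move}) to move each $a^*$ to the left and each $a$ to the right. The contractions join the vertices into chains, and the sum over one chain is the Dyson series for $e^{-th_\La}-e^{-th}$. The rearrangement is legitimate, since the number of partitions of $n$ vertices into chains is at most $n!$ times a factor decaying faster than any exponential.

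The $n$th term of (\ref{wick}) is an $n$-linear function on the trace class with norm at most $1/n!$. Hence the sum converges in norm as $\La\to\infty$.

\item Part one with $t=1$ gives a uniform lower bound on $K_\La$. So the limit $S_t$ is a self-adjoint semigroup with $\|S_t\|\leq e^{Ct}$. Since $K_\La\leq H_0$, Jensen's inequality gives $(\psi,S_t\psi)\geq e^{-t(\psi,H_0\psi)}$ for unit vectors $\psi\in D(H_0)$. Hence $S_t\to1$ strongly as $t\to0$, and $S_t=e^{-tK_\infty}$. Now take Laplace transforms.
\end{enumerate}

\section{Moving impurity}

\subsection{world lines}

We assume that $e^{-t\ep(p)}=\bbE\, e^{ipX_t}$, where $X_t$ is a symmetric L\'evy process in $\bbR^d$ starting at the origin. The main examples are a free impurity and a hopping impurity:
\begin{equation}\label{examples}
\ep(p)=\frac{p^2}{M},\qquad\qquad \ep(p)=\frac2M\sum_{j=1}^d(1-\cos p_j).
\end{equation}
Any other lattice spacing would do as well. We measure the mobility by
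\begin{equation}
\ka=\int_{-1}^1(1-|p|)\big(1-e^{-2\ep(p,0,\dots,0)}\big)dp ,
\end{equation}
and assume $\ka>0$. Note that $\ka<1$. In both examples $\ka$ is of order $\min(1,M^{-1})$.

In the frame of the impurity, the Hamiltonian at total momentum $P$ is the operator on $\cF$
\begin{equation}
H_\La(P)=\ep(P-P_0)+K_\La .
\end{equation}
For $\La<\infty$ it is a bounded perturbation of the multiplication operator $\ep(P-P_0)+H_0$. If $\ep$ is bounded we also allow $\La=\infty$, and then $H_\La(P)\to H_\infty(P)$ in the norm resolvent sense by theorem \ref{one}.

Until section \ref{ground} we keep $\La<\infty$. Expand in the interaction, insert $e^{-t\ep(P-P_0)}=\bbE\,e^{-iX_t(P-P_0)}$ between the vertices, and use (\ref{move}). This gives
\begin{equation}\label{fk}
e^{-TH_\La(P)}=\bbE\big[e^{-iX_T(P-P_0)}\,U_X\big].
\end{equation}
Here $U_X$ is the imaginary time evolution from $0$ to $T$ generated by $H_0-g\,a^*(\rho_{X_t})a(\rho_{X_t})$.

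\subsection{angels}

An angel marks a fermion which sits on the impurity. Once the path is given, its only coordinate is the time. So the angel space for a bounded time interval $J$ is $L^2(J)$. For a one-particle wave function $\psi(t)$ put $(B\psi)(t)=(\rho_{X_t},\psi(t))$. Then the interaction is $-gB^*B$. Let $G=B(\partial_t+h)^{-1}B^*$, where the inverse is the time ordered propagator of the Fermi sea. Explicitly, $G$ has the kernel $G(t-s,X_t-X_s)$ with
\begin{equation}
G(t,x)=\int e^{ikx-\de k^2-t\om(k)}\big(1_{t>0}-1_{|k|<1}\big)\frac{dk}{(2\pi)^d}.
\end{equation}
This is a bounded real function.

\begin{defn}
On $L^2(J)$ let $\Phi=g^{-1}-G$. Let $D(J)$ be the Fredholm determinant of $g\Phi$, that is
\begin{equation}\label{fred}
D(J)=\sum_{n\geq0}\frac{(-g)^n}{n!}\int_{J^n}\det\big[G(t_i-t_j,X_{t_i}-X_{t_j})\big]\,dt_1\cdots dt_n .
\end{equation}
\end{defn}

Wick's theorem, applied to the Dyson series, gives $(\Om,U_X\Om)=D([0,T])$. Since $P_0\Om=0$, we obtain from (\ref{fk})
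\begin{equation}\label{amp}
\cA(T)\equiv(\Om,e^{-TH_\La(0)}\Om)=\bbE\,D([0,T]).
\end{equation}

\subsection{renormalization}

Put $\eta=1/\al$. From now on $\eta$ is small. The constants $C,c>0$ and the required smallness of $\eta$ depend only on $d$. In particular they do not depend on $\La$, $\ep$, the path, or $J$.

Split $G=G_0+G_1$, where
\begin{equation}
G_0(t,x)=1_{0<t<1}\,e^t\,p_{t+\de}(x).
\end{equation}
This is the short time propagator of the empty space, and it contains the ultraviolet divergence. We combine it with the coupling constant:
\begin{equation}
\Phi=\Phi_0-G_1,\qquad \Phi_0=g^{-1}-G_0 .
\end{equation}
Since $G_0$ is a Volterra operator, $\Phi_0$ has the inverse
\begin{equation}
\Theta=(1-gG_0)^{-1}g=g+\theta,\qquad \theta=\sum_{n\geq1}g\,(G_0g)^n .
\end{equation}
The kernel $\theta(t,s)$ vanishes for $t\leq s$. It depends on the increments of the path in $[s,t]$ and does not depend on $J$. So the operator $\Theta$ for a subinterval $J'$ is $1_{J'}\Theta1_{J'}$.

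\begin{lem}\label{theta}
We have $g\leq\eta$ and
\begin{equation}
\|\Theta\|\leq C\eta,\qquad \int_J\int_J|\theta(t,s)|\,dt\,ds\leq C\eta|J|,\qquad |\theta(t,s)|\leq C\eta\,\frac{e^{-|t-s|}}{|t-s|}.
\end{equation}
\end{lem}

\pr The first claim follows from (\ref{g}). Let $\gamma(t)=e^tG_0(t,0)$ and $\vartheta=\sum_{n\geq1}g^{n+1}\gamma^{*n}$, where $*$ is convolution on the half line. Since $0\leq G_0(t,x)\leq G_0(t,0)$ we have
\begin{equation}
0\leq e^{t-s}\theta(t,s)\leq\vartheta(t-s).
\end{equation}
By (\ref{g}) the divergences cancel in
\begin{equation}
\beta\equiv g^{-1}-\int\gamma\ \geq\ \al-\int_0^1(e^{2t}-e^{-t})(4\pi t)^{-d/2}dt\ \geq\ \frac\al2 .
\end{equation}
So the positive measure $\nu=g\,\de_0+\vartheta(t)dt$ has mass $1/\beta\leq2\eta$. This gives the bounds on $\|\Theta\|$ and on the integral.

The Laplace transform of $\nu$ is $(g^{-1}-\hat\gamma)^{-1}$. This implies the two identities
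\begin{equation}
t\vartheta=\nu*\nu*(t\gamma),\qquad \nu*\bar\gamma=1,\qquad\textrm{where }\ \bar\gamma(t)=\beta+\int_t^\infty\gamma .
\end{equation}
For $t\leq1/2$ we have $\int_t^{2t}\gamma\geq2^{-d/2}t\gamma(t)$. For $t\geq1/2$ we have $t\gamma(t)\leq C\leq C\beta$. Thus $t\gamma\leq C\bar\gamma$, and so $t\vartheta\leq C\,\nu*1\leq C\eta$.
\bigskip

\begin{lem}\label{ir}
For every path $\|G_1\|\leq C$. Furthermore
\begin{equation}\label{decay}
|G_1(t,x)|\leq\frac C{1+|t|}\Big((1+|x|)^{-1/2}+(1+|t|)^{-1/3}\Big).
\end{equation}
\end{lem}

\pr For $|t|<1$, $G_1$ is an integral over $|k|<1$ and is bounded uniformly. For $|t|\geq1$ use the energy $\om=R^2-1$ as a variable, and define
\begin{equation}
\sigma(\om,x)=\frac{R^{d-2}e^{-\de R^2}}{2(2\pi)^d}\int_{S^{d-1}}e^{iR\,n\cdot x}\,dn .
\end{equation}
Then $G_1=\int_0^\infty e^{-t\om}\sigma\,d\om$ for $t\geq1$, and $G_1=-\int_{-1}^0e^{-t\om}\sigma\,d\om$ for $t\leq-1$.

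For $|\om|\leq1/2$ the standard decay of the Fourier transform of the sphere, and direct differentiation, give
\begin{equation}\label{sphere}
|\sigma(\om,x)|\leq C(1+|x|)^{-1/2},\qquad|\partial_\om\sigma(\om,x)|\leq C(1+|x|).
\end{equation}
So $|\sigma(\om,x)-\sigma(0,x)|$ is at most $C(1+|x|)^{-1/2}$ and at most $C|\om|(1+|x|)$. Hence it is at most $C|\om|^{1/3}$. For the other values of $\om$ it is at most $C|\om|$. Therefore, uniformly in $x$,
\begin{equation}\label{tail}
G_1(t,x)=\frac{\sigma(0,x)}{t}\,1_{|t|\geq1}+O\big((1+|t|)^{-4/3}\big).
\end{equation}
This proves (\ref{decay}).

The error in (\ref{tail}) gives a bounded operator by Young's inequality. The main term is an integral over $n\in S^{d-1}$ of operators with kernel
\begin{equation}
e^{in\cdot X_t}\ \frac{1_{|t-s|\geq1}}{t-s}\ e^{-in\cdot X_s}.
\end{equation}
Each is unitarily equivalent to the truncated Hilbert transform, which is bounded. Thus $\|G_1\|\leq C$ whatever the path.
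\bigskip

So the renormalized term dominates: $\|\Theta G_1\|\leq C\eta\leq1/2$. Let $E_\La$ be the bottom of the support of the spectral measure of $H_\La(0)$ in the state $\Om$.

\begin{lem}\label{log} \
\begin{enumerate}
\item $D(J)=e^{S(J)}$, where $S(J)$ is real, $|S(J)|\leq C\eta|J|$, and
\begin{equation}\label{S}
S(J)=-g\,G_1(0,0)|J|-\tr(\theta G_1)-\sum_{n\geq2}\frac1n\tr(\Theta G_1)^n .
\end{equation}
\item $H_\La(P)\geq E_\La$ for all $P$, and $|E_\La|\leq C\eta$.
\end{enumerate}
\end{lem}

\pr
\begin{enumerate}
\item We use standard facts about the regularized determinant of Hilbert-Schmidt operators \cite{Sim05}. The series (\ref{fred}) equals $e^{-gG(0,0)|J|}\det_2(1-gG)$, and
\begin{equation}
\textstyle\det_2\big((1-A)(1-A')\big)=\det_2(1-A)\det_2(1-A')\,e^{-\tr AA'} .
\end{equation}
Apply this to $1-gG=(1-gG_0)(1-\Theta G_1)$. The Volterra factor has $\det_2=1$. Also $gG_0\Theta=\theta$ and $G(0,0)=G_1(0,0)$. Expanding $\log\det_2(1-\Theta G_1)$ gives (\ref{S}). All kernels are real. The bound follows from lemmas \ref{theta} and \ref{ir}, which give $\|G_1\|_2^2\leq C|J|$.

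\item The bound on $E_\La$ follows from part one and (\ref{amp}). Let $\psi$ be a product of $n$ operators $a(f)$ or $a^*(f)$ applied to $\Om$. Such vectors span a dense set, and $e^{-iX_TP_0}\psi$ has the same form with translated functions. By Wick's theorem $(e^{-iX_TP_0}\psi,U_X\psi)$ is, up to a sign, the series (\ref{fred}) with each determinant bordered by $n$ rows and columns. Fredholm's formula for minors sums it to
\begin{equation}
\pm D([0,T])\,\det\big[\,G_{ij}+(v_i,(1-gG)^{-1}g\,v_j')\,\big]_{i,j\leq n}.
\end{equation}
Here $G_{ij}$ are free propagators between external fields, and $v_i(t),v_j'(t)$ are free propagators between an external field and the world line. They are bounded uniformly in $T$ and the path, with constants depending on $\psi$ and $\La$. Also $(1-gG)^{-1}g=(1-\Theta G_1)^{-1}\Theta$ has norm at most $C\eta$. Since $D>0$, (\ref{fk}) gives
\begin{equation}
(\psi,e^{-TH_\La(P)}\psi)\leq C_{\psi,\La}(1+T)^n\cA(T)\leq C_{\psi,\La}(1+T)^ne^{-TE_\La}.
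\end{equation}
So the spectral measure of each such $\psi$ is supported in $[E_\La,\infty)$.
\end{enumerate}

\subsection{locality}

Next we write $S$ as a sum of terms attached to intervals. Let $Y_t$ be the first coordinate of $X_t$.

\begin{defn}
For an interval $I$ with $|I|\geq1$ put
\begin{equation}
u_I=|I|^{-2/3}+|I|^{-2}\int_I\int_I\frac{dt\,ds}{1+|Y_t-Y_s|}.
\end{equation}
\end{defn}

Thus $u_I\leq2$, and $u_I$ is small if $I$ is long and the path spreads out during $I$.

\begin{lem}\label{three}
Let $I$ consist of three consecutive intervals $I_-,I_0,I_+$, with $|I|\geq1$ and $|I_0|\geq|I|/4$. Then
\begin{equation}\label{cmi}
\big|S(I)-S(I_-\cup I_0)-S(I_0\cup I_+)+S(I_0)\big|\leq C\eta\,u_I .
\end{equation}
\end{lem}

\pr We work on $L^2(I)$. Let $\chi$ be the continuous function which is $0$ on $I_-$, is $1$ on $I_+$, and is linear on $I_0$. Then $|\chi(t)-\chi(s)|\leq4|t-s|/|I|$. The pointwise bounds in lemmas \ref{theta} and \ref{ir} give the Hilbert-Schmidt estimates
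\begin{equation}\label{comm}
\|[\Theta,\chi]\|_2^2\leq C\eta^2|I|^{-1}\leq C\eta^2u_I,\qquad\|[G_1,\chi]\|_2^2\leq Cu_I .
\end{equation}

For $z_\pm\in[0,1]$ put $\zeta=z_-1_{I_-}+1_{I_0}+z_+1_{I_+}$ and
\begin{equation}
F(z_-,z_+)=-\tr(\zeta\theta\zeta G_1)-\sum_{n\geq2}\frac1n\tr(\zeta\Theta\zeta G_1)^n .
\end{equation}
At the four corners of the unit square, $F$ gives the four values of $S$ in (\ref{cmi}), except for the first term of (\ref{S}). That term cancels in (\ref{cmi}). So it suffices to bound $\partial_{z_-}\partial_{z_+}F$.

The mixed derivative of the $n$th trace, $n\geq1$, is a sum of at most $4n^2$ terms $\tr(1_{I_-}A\,1_{I_+}A')$. Here $A,A'$ are products which together contain $n$ factors $\Theta$ (or $\theta$, if $n=1$), $n$ factors $G_1$, and some factors $\zeta$. Now
\begin{equation}
1_{I_-}A\,1_{I_+}=1_{I_-}[A,\chi]1_{I_+},\qquad 1_{I_+}A'1_{I_-}=-1_{I_+}[A',\chi]1_{I_-}.
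\end{equation}
So each term is at most $\|[A,\chi]\|_2\|[A',\chi]\|_2$. Expand the commutators by the Leibniz rule, noting that $\zeta$ commutes with $\chi$. By (\ref{comm}) and the operator bounds $\|\Theta\|\leq C\eta$, $\|G_1\|\leq C$, each term is at most $n^2(C\eta)^nu_I$. Summing over $n$ gives the result.
\bigskip

Now let $T\geq2$ be a power of two, and cut $[0,T]$ into unit \textit{cells}. The \textit{step} in the cell $[j,j+1]$ is the path $(X_{j+t}-X_j)_{0\leq t\leq1}$. The steps are independent and identically distributed. We define three kinds of intervals $I\subset[0,T]$, called \textit{bonds}, each with a function $\phi_I$.
\begin{itemize}
\item A single cell, with $\phi_I=S(I)$.
\item Two adjacent cells $I_-,I_+$, with $\phi_I=S(I)-S(I_-)-S(I_+)$.
\item The smallest interval containing two dyadic intervals $I_-,I_+$ of equal length at least $1$, which do not touch, but whose dyadic parents do. If $I_0$ is the gap between them, $\phi_I$ is the combination in (\ref{cmi}).
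\end{itemize}
The \textit{size} of a bond is the power of two $\ell$ with $\ell/2<|I|\leq\ell$. Two unions of cells \textit{meet} if they share a cell.

\begin{lem}\label{bonds} \
\begin{enumerate}
\item $\phi_I$ depends only on the steps in $I$, and $|\phi_I|\leq C\eta u_I$.
\item At most $C(1+|J|/\ell)$ bonds of size $\ell$ meet a given interval $J$.
\item $S([0,T])=\sum_I\phi_I$. The bonds with $T/2$ as an interior point contribute
\begin{equation}\label{cross}
W\equiv S([0,T])-S([0,T/2])-S([T/2,T]).
\end{equation}
\end{enumerate}
\end{lem}

\pr A bond of the third kind has $|I|=3|I_-|$ or $4|I_-|$, and $|I_0|\geq|I_-|$. Its endpoints are multiples of $|I_-|$. This gives part two. Part one follows from lemma \ref{three} for the third kind and from lemma \ref{log} for the other two.

For part three let $S_{ij}$ be the value of $S$ on the cells $i,\dots,j$, with $S_{ij}=0$ for $i>j$. For $i\leq j$ put
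\begin{equation}
s_{ij}=S_{ij}-S_{i+1,j}-S_{i,j-1}+S_{i+1,j-1}.
\end{equation}
By telescoping $S_{kl}=\sum_{k\leq i\leq j\leq l}s_{ij}$. The terms with $j=i$ and $j=i+1$ are the first two kinds of $\phi_I$. For the third kind $\phi_I=\sum_{i\in I_-,\,j\in I_+}s_{ij}$. Every pair of cells which do not touch occurs in exactly one such sum, the one given by their largest dyadic ancestors which do not touch. Finally, $W$ is the sum of $s_{ij}$ over pairs on opposite sides of $T/2$, and no $I_\pm$ has $T/2$ as an interior point.

\subsection{recoil}

The bound $u_I\leq2$ only gives $|W|\leq C\eta\log T$, which is the behavior of a fixed impurity. We must show that $u_I$ is small on average, in the interacting measure.

For numbers $\la_I\in[0,1]$ let $\mu_\la$ be the probability measure whose density, with respect to the law of the steps, is proportional to $\exp(\sum_I\la_I\phi_I)$. To \textit{delete} a bond is to set $\la_I=0$. Since $|\phi_I|\leq C\eta$, deleting $n$ bonds changes $\mu_\la$ by a density between $e^{-C\eta n}$ and $e^{C\eta n}$. The same holds for its conditional measures.

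The appendix attaches to a real random variable $\xi$ a concentration $q(\xi)\in(0,1]$ and a spread $r(\xi)=q(\xi)^{-1}-1$. For the free process $1-q(Y_1)=\ka$.

\begin{lem}\label{local}
There is an absolute constant $N$, a power of two, with the following property. Let $J$ consist of $L=N^j$ consecutive cells. Suppose that $\la_I=0$ for all bonds of size greater than $L$ which meet $J$. Then under $\mu_\la$, conditioned on the steps outside $J$, the increment $Y(J)$ of $Y$ across $J$ satisfies
\begin{equation}
r(Y(J))\geq c\,\ka L^{1/5}.
\end{equation}
\end{lem}

\pr Let $r_L$ be the infimum of the left side over all such $J$, $\la$, and outside steps. If $L=1$ only one bond acts on $J$. So $r_1\geq c\ka$ by part one of lemma \ref{conc}.

Now let $|J|=NL$. Delete the bonds with size in $(L,NL]$ which meet $J$. There are at most $CN$ of them, so the spread changes by a factor of at most $e^{C\eta N}$. Cut $J$ into $N$ intervals of length $L$, and let $J_1,\dots,J_{N/2}$ be every second one. No remaining bond meets two of the $J_i$. Hence, conditioned on all steps outside their union, the increments $Y(J_i)$ are independent, and each has spread at least $r_L$.

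With this conditioning $Y(J)$ is their sum plus a constant. By part three of lemma \ref{conc} its spread is at least $c(N/2)^{1/4}r_L$. Since $q$ is convex in the law, the bound survives when we average over the steps in $J$ outside the $J_i$. Thus
\begin{equation}
r_{NL}\geq c\,(N/2)^{1/4}e^{-C\eta N}r_L .
\end{equation}
Choose $N$ large and then $\eta$ small, so that $r_{NL}\geq N^{1/5}r_L$.
\bigskip

It remains to restore the long bonds. Let $m_\ell$ be the supremum of $\mu_\la(u_I)$ over all $\la$ and all bonds of size $\ell$.

\begin{lem}\label{spread}
Uniformly in $T$ we have $m_\ell\leq C\ka^{-1/2}\ell^{-1/10}$.
\end{lem}

\pr Fix a bond $I$ of size $\ell$ and any $\la$. Let $\la'$ be obtained by deleting all bonds of size greater than $\ell$ which meet $I$.

First we estimate $\mu_{\la'}(u_I)$. Take $s,t\in I$ with $t-s\geq2$, and let $L$ be the largest power of $N$ with $L+1\leq t-s$. Then $L\geq c(t-s)$, and $[s,t]$ contains an interval $J$ of $L$ cells. Delete the bonds with size in $(L,\ell]$ which meet $J$. There are at most $C\log(\ell/L)$ of them, so this costs a factor $(\ell/L)^{C\eta}$. Given the steps outside $J$, the difference $Y_t-Y_s$ is $Y(J)$ plus a constant. By lemma \ref{local} and part two of lemma \ref{conc},
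\begin{equation}
\mu_{\la'}\Big(\frac1{1+|Y_t-Y_s|}\Big)\leq C\ka^{-1/2}\Big(\frac{\ell}{|t-s|}\Big)^{C\eta}|t-s|^{-1/10}.
\end{equation}
This is trivially true for $|t-s|<2$ as well. Averaging over $s,t\in I$ gives $\mu_{\la'}(u_I)\leq C\ka^{-1/2}\ell^{-1/10}$.

Now interpolate linearly from $\la'$ to $\la$. The derivative of the expectation of $u_I$ is the sum over the deleted bonds $I'$ of $\la_{I'}\textrm{Cov}(u_I,\phi_{I'})$. Since $0\leq u_I\leq2$, each covariance is at most twice the expectation of $|\phi_{I'}|$. This is at most $C\eta\,m_{\ell'}$ if $I'$ has size $\ell'$. At most $C$ bonds of each size $\ell'>\ell$ meet $I$. Hence, with the sum over powers of two,
\begin{equation}
m_\ell\leq C\ka^{-1/2}\ell^{-1/10}+C\eta\sum_{\ell'>\ell}m_{\ell'} .
\end{equation}
There are finitely many sizes, so $m=\max_\ell\ell^{1/10}m_\ell$ is finite. It satisfies $m\leq C\ka^{-1/2}+C\eta\,m$, and the result follows for small $\eta$.

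\subsection{ground state}\label{ground}

Let $Z_\La$ be the squared norm of the projection of $\Om$ onto the eigenspace of $H_\La(0)$ at the bottom of its spectrum. If there is no such eigenvector, put $Z_\La=0$. The main result is the following.

\begin{thm}\label{main}
There are constants $\al_0,C$, depending only on $d$, such that the following hold for $\al\geq\al_0$, any dispersion $\ep$ with $\ka>0$, and $1\leq\La<\infty$.
\begin{enumerate}
\item $H_\La(0)$ has a ground state in $\cF$. Its energy is $\inf_P\inf\textrm{\rm spec}\,H_\La(P)$.
\item The quasiparticle weight satisfies
\begin{equation}\label{Z}
Z_\La\geq(\ka/2)^{C/\al}.
\end{equation}
\item If $\ep$ is bounded, both statements also hold for the point interaction $\La=\infty$.
\end{enumerate}
\end{thm}

\pr We prove the first two parts together. Let $\mu$ be the measure with all $\la_I=1$. By (\ref{amp}), (\ref{cross}), the independence of the steps, and Jensen's inequality,
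\begin{equation}
\frac{\cA(T/2)^2}{\cA(T)}=\mu(e^{-W})\geq e^{-\mu(W)}.
\end{equation}
At most $C$ bonds of each size contribute to $W$. So by lemmas \ref{bonds} and \ref{spread},
\begin{equation}
|\mu(W)|\leq C\eta\sum_{\ell=1,2,4,\dots}\min\big(2,\ C\ka^{-1/2}\ell^{-1/10}\big)\leq C\eta\log(2/\ka).
\end{equation}
Thus $\cA(T/2)^2/\cA(T)\geq(\ka/2)^{C\eta}$ whenever $T$ is a power of two.

Let $\varsigma$ be the spectral measure of $H_\La(0)$ in the state $\Om$, and write $E=E_\La$. For $\tau>0$ the Schwarz inequality gives
\begin{equation}
\cA(T/2)\leq\varsigma([E,E+\tau])^{1/2}\cA(T)^{1/2}+e^{-T(E+\tau)/2}.
\end{equation}
Also $\cA(T)\geq c_\tau e^{-T(E+\tau/2)}$ with $c_\tau>0$, because $E$ is in the support of $\varsigma$. Let $T\to\infty$ and then $\tau\to0$. We obtain $\varsigma(\{E\})\geq(\ka/2)^{C\eta}$. By lemma \ref{log}, $E$ is the bottom of the spectrum over all $P$. This proves parts one and two.

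For part three we have norm resolvent convergence with a uniform lower bound. So the bottom of the spectrum converges for each $P$. In particular $E_\La\to E_\infty$, the bottom for $P=0$, and $H_\infty(P)\geq E_\infty$. The spectral measures of $\Om$ converge weakly. Hence the limit measure gives mass at least $\limsup Z_\La$ to every closed interval centered at $E_\infty$, and therefore to the point $E_\infty$.
\bigskip

\res
\begin{enumerate}
\item For the examples (\ref{examples}) with $M\geq2$ the bound reads $Z\geq M^{-C/\al}$. A power law for heavy impurities was predicted in \cite{RK95}. We do not obtain the exact exponent. For fixed $M$ the bound shows that $Z\to1$ as $\al\to\infty$.

\item The condition $d\geq2$ enters through the decay in (\ref{sphere}). For $d=1$ the function $\sigma(0,x)$ is a multiple of $\cos x$, and spreading of the path gains nothing.

\item For $\ep(p)=p^2/M$ the theorem holds at every finite $\La$, but (\ref{g}) is not the right renormalization for a delta function. The reduced mass calls for a coupling constant larger by a factor $1+1/M$. Then $\al\to-\infty$, and lemma \ref{theta} fails on paths which are nearly at rest. This case remains open. So does strong attraction, where the impurity is expected to bind a fermion and $Z$ is expected to vanish.
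\end{enumerate}

\subsection{extensions}

The same proof applies to local potentials. Let $V$ be real and bounded, of either sign, and zero outside a ball $\cO$. Define $A_\La:\cF\to L^2(\cO,\cF)$ by $(A_\La\psi)(z)=a(\rho_z)\psi$, and put
\begin{equation}
H^\#_\La(P)=\ep(P-P_0)+H_0+A_\La^*VA_\La .
\end{equation}
To remove the cutoff, split a function $\hat f$ at $|k|=k_0\geq2$. Use $\|a(f)\|=\|f\|$ for the low momenta, and Plancherel's theorem in $z$ for the high momenta. This gives
\begin{equation}
\int_\cO\|a(f_z)\psi\|^2dz\leq Ck_0^d\sup_{|k|\leq k_0}|\hat f|^2\,\|\psi\|^2+Ck_0^{-2}\sup_k|\hat f|^2\,(\psi,H_0\psi).
\end{equation}
Apply it to $\rho_\La$ and to $\rho_\La-\rho_{\La'}$. We find that the interaction is infinitesimally form bounded by $H_0$, uniformly in $\La$, and that $A_\La(H_0+1)^{-1/2}$ converges in norm. So $H^\#_\La(P)$ converges in the norm resolvent sense to the form sum
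\begin{equation}
H^\#(P)=\ep(P-P_0)+H_0+\int V(z)\,a^*(z)a(z)\,dz .
\end{equation}
Here $\ep$ need not be bounded. With $\ep(p)=p^2/M$ this is the usual continuum Fermi polaron.

We also consider fermions on $\bbZ^d$. Then $k$ ranges over the Brillouin zone, $\om(k)=2\sum_j(1-\cos k_j)-E_F$, and the sea fills $\{\om<0\}$. We assume that the Fermi surface $\{\om=0\}$ is nonempty, that $\nabla\om\neq0$ on it, and that its Gaussian curvature nowhere vanishes. This holds for instance at low filling. With the hopping dispersion in (\ref{examples}) put
\begin{equation}
H^{\rm Hub}(P)=\ep(P-P_0)+H_0+U\,a^*(0)a(0).
\end{equation}
For $M=1$ this is the Hubbard model with one reversed spin.

\begin{thm} \
\begin{enumerate}
\item There are $\eta_0,C>0$, depending only on $d$ and $\cO$, such that if $\|V\|_\infty\leq\eta_0$ and $\ka>0$ then $H^\#(0)$ has a ground state. Its energy is the infimum over all $P$, and
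\begin{equation}
Z\geq(\ka/2)^{C\|V\|_\infty}.
\end{equation}
\item The same holds for $H^{\rm Hub}$, with $|U|$ in place of $\|V\|_\infty$ and with constants depending only on $d$ and $E_F$.
\end{enumerate}
\end{thm}

\pr After lemmas \ref{theta} and \ref{ir} the argument used only their conclusions and the formula $\Theta=(1-gG_0)^{-1}g$. It did not use the sign or the inverse of $g$. So it suffices to check these two lemmas.
\begin{enumerate}
\item Take $\La<\infty$ and $\eta=\|V\|_\infty$. The angel now has a position relative to the impurity, and its space is $L^2(J\times\cO)$. The kernel of $G$ is $G(t-s,X_t+z-X_s-z')$, and $g$ is multiplication by $-V(z)$. The first term of (\ref{S}) becomes $G_1(0,0)|J|\int V$. Absolute values of kernels at fixed times are to be read as Hilbert-Schmidt norms on $L^2(\cO)$.

Since $z-z'$ is bounded, (\ref{decay}) is unchanged. The bound on $\|G_1\|$ holds with the phases $e^{in\cdot(X_t+z)}$.

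At time difference $t$, the operator $G_0$ on $L^2(\cO)$ has norm at most $e$ and Hilbert-Schmidt norm at most $Ct^{-d/4}$. Hence $\|\Theta\|\leq C\eta$. In the $n$th term of $\theta(t,s)$ there are $n$ time differences in $(0,1)$ with sum $t-s$. So $n\geq t-s$, and one of them is at least $(t-s)/n$. Taking the Hilbert-Schmidt norm on that factor gives
\begin{equation}
|\theta(t,s)|\leq\sum_{n\geq t-s}n^2(C\eta)^{n+1}(t-s)^{-d/4}\leq C\eta\,e^{-2(t-s)}(t-s)^{-d/4}.
\end{equation}
This implies the remaining bounds in lemma \ref{theta}. We obtain the result for $H^\#_\La$ uniformly in $\La$, and pass to the limit as in theorem \ref{main}.

\item No cutoff is needed. Take $g=-U$ and $\eta=|U|$, and let $G_0(t,x)$ be the kernel of $e^{-th}$ for $0<t<1$ and zero otherwise. It is bounded, so $|\theta(t,s)|\leq\sum_{n\geq t-s}(C\eta)^{n+1}$, which gives lemma \ref{theta}.

For lemma \ref{ir} let $\sigma(\om,x)$ be the Fourier transform of the measure $(2\pi)^{-d}|\nabla\om|^{-1}dS$ on the surface of energy $\om$. For $|\om|$ less than some $\om_0>0$, the bounds (\ref{sphere}) hold by stationary phase and by differentiation. The other energies contribute $O(e^{-\om_0|t|})$ to $G_1$. So (\ref{tail}) holds. Its main term is again an integral of conjugated Hilbert transforms, now over the Fermi surface.
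\end{enumerate}

\appendix

\section{Concentration of sums}

For a real random variable $\xi$, with an independent copy $\xi'$, define
\begin{equation}
q(\xi)=\int_{-1}^1(1-|p|)\,|\bbE e^{ip\xi}|^2dp=\bbE\,k(\xi-\xi'),\qquad k(x)=\Big(\frac{\sin(x/2)}{x/2}\Big)^2,
\end{equation}
and $r(\xi)=(1-q(\xi))/q(\xi)$. Part three below is a variant of Kesten's inequality \cite{Kes69}. We include a proof, which uses level sets of the characteristic function in the manner of Hal\'asz \cite{Hal77}.

\begin{lem}\label{conc} \
\begin{enumerate}
\item $q$ is translation invariant and convex in the law of $\xi$. If one law has a density between $A^{-1}$ and $A$ with respect to another, their values of $r$ differ by a factor of at most $A^4$.
\item $\bbE(1+|\xi|)^{-1}\leq C\sqrt{q(\xi)}$.
\item If $\xi_1,\dots,\xi_n$ are independent, then $r(\xi_1+\dots+\xi_n)\geq c\,n^{1/4}\min_ir(\xi_i)$.
\end{enumerate}
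\end{lem}

\pr
\begin{enumerate}
\item Invariance and convexity follow from the first formula for $q$. Since $0\leq k\leq1$, the second formula shows that $q$ and $1-q$ each change by a factor of at most $A^2$.

\item Let $\pi_j$ be the probability that $\xi\in[j,j+1)$. Then $\sum_j\pi_j^2\leq q/k(1)$. Apply the Schwarz inequality to $\sum_j\pi_j/(1+|j|)$.

\item By H\"older's inequality it suffices to treat identically distributed $\xi_i$. Let $f(p)=|\bbE e^{ip\xi_1}|^2$ and $q_n=\int_{-1}^1(1-|p|)f^n\,dp$. Put $v=1-q_1$ and $w=\sqrt{1-f}$. Then $q_n\leq q_1$ and $v=\int_{-1}^1(1-|p|)w^2dp$. The function $w$ is even and continuous. It is subadditive, since $2w(p)^2=\bbE|1-e^{ip(\xi_1-\xi_1')}|^2$.

Suppose first that $v\leq n^{-1/2}$. For $|p|\leq1$ we have $1-\cos px\leq C(1-k(x))$, so $w^2\leq Cv\leq Cn^{-1/2}$. Hence $1-f^n\geq1-e^{-\sqrt n\,w^2}\geq c\sqrt n\,w^2$. Thus $1-q_n\geq c\sqrt n\,v$, which gives the claim.

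Suppose now that $v>n^{-1/2}$. For $0<s\leq1/2$ let $A_s=\{p\in[-1,1]:w(p)\leq s\}$. Since $w(0)=0$ and $\max_{[0,1]}w\geq\sqrt v$, we can choose $p_j\in[0,1]$ with $w(p_j)=3js$ for all integers $0\leq j\leq\sqrt v/(12s)$. By subadditivity the sets $A_s+p_j$ are disjoint. They lie in $[-2,2]$, and on them $w\leq3/4$, so that $f\geq7/16$. Since $k(4x)\leq k(x)$,
\begin{equation}
\int_{-2}^2f\,dp\leq2\int_{-4}^4\Big(1-\frac{|p|}4\Big)f\,dp=8\,\bbE\,k\big(4(\xi_1-\xi_1')\big)\leq8q_1 .
\end{equation}
It follows that $|A_s|\leq Cq_1s/\sqrt v$. Where $w>1/2$ we have $f^n\leq(3/4)^{n-1}f$, and everywhere $f^n\leq e^{-nw^2}$. Therefore
\begin{equation}
q_n\leq\Big(\frac34\Big)^{n-1}q_1+\int_0^\infty2ns\,e^{-ns^2}\,|A_{\min(s,1/2)}|\,ds\leq\frac{Cq_1}{\sqrt{nv}}\leq Cn^{-1/4}q_1 .
\end{equation}
Together with $1-q_n\geq v$ this gives the claim.
\end{enumerate}

\end{document}
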